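# Asymptotic analysis of random polytopes with many facets, and applications to Sylvester's problem and Poisson–Voronoi cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the exponential asymptotics of the probability that $n$ random half-spaces bound a polytope with $n$ facets close to a given convex body. We give two applications. If $p(n,K)$ is the probability that $n$ uniform points of a convex body $K\subset\mathbb R^d$ are in convex position, then $n^{2/(d-1)}p(n,K)^{1/n}$ converges, and the points concentrate near bodies of maximal affine surface area in $K$. This answers a question of Bárány. The analogous limit exists for the number of facets of Poisson–Voronoi and isotropic Poisson hyperplane cells, and cells with many facets are asymptotically spherical. In the plane, a shot noise representation of the cell yields a proof of Hilhorst's formula for the probability of $n$ sides, including its constant.

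## 1 Introduction

We study random polytopes
$$P=\bigcap_{i=1}^n\{x\in\mathbb R^d:\ x\cdot u_i\le r_i\},\qquad |u_i|=1,\quad r_i\in\mathbb R,\tag{1}$$
on the rare event that each of the $n$ half-spaces contributes a facet. Two classical questions reduce to this event.

The first, obtained by polarity, is Sylvester's problem. It asks for the probability $p(n,K)$ that $n$ independent uniform points of a convex body $K$ are all vertices of their convex hull. Valtr [21] computed it for parallelograms. Bárány [1] proved that in the plane $n^2p(n,K)^{1/n}$ converges and the convex hull has a limit shape. Morin [16] found exact asymptotics for regular polygons. For $d\ge3$, Bárány [2] showed that $n^{2/(d-1)}p(n,K)^{1/n}$ stays between two positive constants. The existence of the limit and the asymptotic shape were left open; see also [3].

The second question concerns the number $N$ of facets of a cell in a Poisson tessellation. Cells of large size are nearly spherical in isotropic models [12], but much less is known when $N$ is large. For the typical cell of a hyperplane tessellation, Bonnet, Calka and Reitzner [4] proved that $n^{2/(d-1)}\mathbb P(N=n)^{1/n}$ is bounded above and below, and that cells with many facets are not flat. The limit and the shape were left open. For planar cells, Hilhorst [8] and Hilhorst and Calka [10] derived exact asymptotic formulas by non-rigorous expansions from statistical mechanics. A heuristic theory in higher dimensions is given in [9].

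Our contributions are: $(i)$ the existence of Bárány's limit in all dimensions, with a large deviation principle for the shape; $(ii)$ the existence of the corresponding limit for Poisson cells, and their convergence to a ball; $(iii)$ a proof of Hilhorst's formula, with the Gaussian fluctuations of the cell boundary. To our knowledge, $(i)$ and $(ii)$ were open for every $d\ge3$, and $(iii)$ had no rigorous proof.

The planar argument parallels the analysis of Poisson shot noise by Torrisi and Leonardi [20], which rests on mod-$\phi$ convergence [6]. They factor a Laplace transform into that of a compound Poisson reference law and a residue, which accounts for the memory of the shots. They then prove that the residue converges and read off probabilities at a saddle point. We use a similar split into a reference law and a residue, without invoking their theorems.

In every dimension, we compare the generating function of the number of facets with a product over independent blocks. The error is negligible on the exponential scale. Approximation by paraboloid patches goes back to Gruber [7], and the separate treatment of singular boundary points follows the spirit of Ludwig and Reitzner [13].

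In the plane we follow the residue to its limit. To first order, the support function of the cell is a shot noise on the circle, driven by exponential marks placed at every second point of a conditioned Poisson process. The residue is a bounded functional of this driving noise, and the limit of its mean gives Hilhorst's constant.

Section 2 collects preliminaries and Section 3 states the general result. Sections 4 and 5 contain the applications. The proofs are gathered in Section 6.

## 2 Preliminaries

Throughout, $d\ge2$ and
$$D:=d-1,\qquad a:=\frac{d-1}{d+1},\qquad\text{so that}\quad \frac1a=1+\frac2D .$$
We write $|\cdot|$ for volume and for the Euclidean norm, $B$ for the unit ball, and $S$ for the unit sphere. The surface measure $du$ on $S$ has total mass $\omega$, and $\langle F\rangle:=\omega^{-1}\int_SF\,du$. The letters $C,c$ denote positive constants that do not depend on $n$.

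### 2.1 Convex bodies

Our general reference is [17]. Let $\mathcal K$ be the space of non-empty compact convex subsets of $\mathbb R^d$, with the Hausdorff distance $d_H(L,L')=\sup_S|h_L-h_{L'}|$, where $h_L$ is the support function. Closed bounded subsets of $\mathcal K$ are compact.

By Alexandrov's theorem, $h_L$ has a second order Taylor expansion at almost every $u\in S$. Let $f_L(u)$ be the determinant of its Hessian on $u^\perp$. If $\Delta$ is the spherical Laplacian, then $h_L+D^{-1}\Delta h_L$ is a non-negative measure. By the arithmetic–geometric mean inequality, the density $\sigma_L$ of its absolutely continuous part satisfies
$$f_L^{1/D}\le\sigma_L.\tag{2}$$

The affine surface area $\Omega(M)$ is the integral over $\partial M$ of the Gauss curvature raised to the power $1/(d+1)$. It is zero if $M$ has empty interior. It is upper semicontinuous [14]. For bodies with interior points, $\Omega(M)^{1/a}\le d\,\omega^{2/D}|M|$, with equality exactly for ellipsoids. If $0\in\operatorname{int}M$ and $L$ is the polar body of $M$, Hug's duality formula [11] reads
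$$\Omega(M)=\int_Sh_L^{-D}f_L^{1/(d+1)}\,du.\tag{3}$$

### 2.2 Poisson cells

Let $\alpha\ge1$ and put
$$\mu_\alpha(du,dr):=\frac\alpha\omega|r|^{\alpha-1}\,du\,dr,\qquad\Phi(L):=\langle h_L^\alpha\rangle .$$
The *zero cell with exponent $\alpha$* is the intersection $Z$ of the half-spaces $\{x\cdot u\le r\}$, where $(u,r)$ runs over a Poisson process on $S\times(0,\infty)$ with intensity $\mu_\alpha$ [12]. Up to a dilation, $\alpha=d$ gives the typical Poisson–Voronoi cell. The choice $\alpha=1$ gives the Crofton cell of the stationary isotropic hyperplane tessellation.

Let $N$ be the number of facets. With $P$ as in (1), the Mecke formula [18] gives
$$\mathbb P(N=n,\ Z\in\mathcal E)=\frac1{n!}\int_{\{\text{all }r_i>0\}}\mathbf 1\{P\in\mathcal E\text{ has $n$ facets}\}\,e^{-\Phi(P)}\,d\mu_\alpha^{n}.\tag{4}$$
Here and below, "$P$ has $n$ facets" includes the requirement that $P$ is bounded.

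We also consider the *typical cell* of the hyperplane tessellation, for which $\alpha=1$. For translation invariant $\mathcal E$, it satisfies (4) up to a constant factor, with the condition $r_i>0$ replaced by the condition that the Steiner point of $P$ lies in $B$.

### 2.3 Two elementary tools

Since $1/a>1$, we have
$$\sum_{n\ge0}\frac{x^n}{(n!)^{1/a}}\le\Big(\sum_{n\ge0}\frac{x^{an}}{n!}\Big)^{1/a}=e^{x^a/a},\qquad x\ge0.\tag{5}$$
The next lemma is a form of the upper bound in [2].

**Lemma 2.1.** *Let $\Pi\subset\mathbb R^d$ be a parallelepiped. Let $v_n$ be the Lebesgue measure of the set of $n$-tuples in $\Pi$ that lie on the boundary of their convex hull. With $C$ depending only on $d$,*
$$\frac{v_n}{n!}\le\frac{(C|\Pi|)^n}{(n!)^{1/a}},\qquad\sum_{n\ge0}\frac{\lambda^nv_n}{n!}\le e^{C(\lambda|\Pi|)^a},\quad\lambda>0.$$

We also use a standard identity for periodic Jacobi matrices [19, Chapter 7]. Let $J$ be a symmetric cyclic tridiagonal $n\times n$ matrix, $n\ge3$, with entries $J_{i,i+1}=b_i>0$, indices being taken modulo $n$. If $T$ is the transfer matrix over one period of the recurrence $Jy=0$, then
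$$|\det J|=|2-\operatorname{tr}T|\prod_{i=1}^nb_i.\tag{6}$$

## 3 Polytopes with many facets

Let $\rho:S\times\mathbb R\to[0,\infty)$ be continuous, and put $\mu:=\rho\,du\,dr$. For $L\in\mathcal K$ define
$$A_\rho(L):=\int_S\rho(u,h_L(u))^a\,f_L(u)^{1/(d+1)}\,du,$$
which is finite by (2). Let $\mathcal P_n(L,\varepsilon)$ be the set of tuples $(u_i,r_i)_{i\le n}$ such that $P$ has $n$ facets and $d_H(P,L)\le\varepsilon$.

**Theorem 3.1.** *There is a constant $c_d\in(0,\infty)$, depending only on $d$, such that the following holds for all $L\in\mathcal K$.*

*$(i)$ We have*
$$\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}n^{2/D}\mu^n(\mathcal P_n(L,\varepsilon))^{1/n}\le c_dA_\rho(L)^{1/a}.$$

*$(ii)$ If $\rho(u,h_L(u))>0$ for all $u\in S$, then for every $\varepsilon>0$*
$$\liminf_{n\to\infty}n^{2/D}\mu^n(\mathcal P_n(L,\varepsilon))^{1/n}\ge c_dA_\rho(L)^{1/a}.$$

No smoothness of $L$ is assumed.

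## 4 Application to Sylvester's problem

Let $K\subset\mathbb R^d$ be a convex body with interior points, and set
$$\Omega^*(K):=\max\{\Omega(M):\ M\in\mathcal K,\ M\subset K\}.$$
Let $K_n$ be the convex hull of $n$ independent uniform points of $K$, conditioned to have $n$ vertices.

**Theorem 4.1.** *$(i)$ For every $d\ge2$,*
$$\lim_{n\to\infty}n^{\frac2{d-1}}\,p(n,K)^{1/n}=c_d\,\frac{\Omega^*(K)^{\frac{d+1}{d-1}}}{|K|}.$$

*$(ii)$ On $\{M\in\mathcal K:M\subset K\}$, the sequence $K_n$ satisfies the large deviation principle with speed $n$ and rate function*
$$M\mapsto\frac{d+1}{d-1}\log\frac{\Omega^*(K)}{\Omega(M)}.$$
*In particular, the distance from $K_n$ to the set of maximizers of $\Omega$ in $K$ tends to zero in probability.*

By the affine isoperimetric inequality in Subsection 2.1, the limit in $(i)$ is at most $c_d\,d\,\omega^{2/D}$, with equality exactly when $K$ is an ellipsoid. In that case $K_n\to K$ in probability.

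## 5 Application to Poisson cells

### 5.1 The number of facets and the limit shape

Let $\mathcal B:=\{B\}$ if $\alpha>1$. If $\alpha=1$, let $\mathcal B$ be the set of all balls of radius one.

**Theorem 5.1.** *Let $Z$ be the zero cell with exponent $\alpha\ge1$, or the typical cell of the isotropic hyperplane tessellation.*

*$(i)$ We have*
$$\lim_{n\to\infty}n^{\frac2{d-1}}\,\mathbb P(N=n)^{1/n}=c_d\,\alpha\,\omega^{\frac2{d-1}}.$$

*$(ii)$ For every $\varepsilon>0$ there is $c>0$ such that, for all large $n$,*
$$\mathbb P\big(d_H(\Phi(Z)^{-1/\alpha}Z,\mathcal B)\ge\varepsilon\ \big|\ N=n\big)\le e^{-cn}.$$

### 5.2 Sharp asymptotics in the plane

Let $H^1$ and $H^{-1}$ be the Sobolev spaces on $\mathbb R/2\pi\mathbb Z$. Write $\hat\xi(k):=(2\pi)^{-1}\int\xi e^{-ik\theta}d\theta$ and
$$\Lambda_k:=k^4+(\alpha-3)k^2+\alpha^2.$$

**Theorem 5.2.** *Let $d=2$, and let $Z$ be the zero cell with exponent $\alpha>1$, where $\alpha$ is not the square of an integer.*

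*$(i)$ As $n\to\infty$,*
$$\mathbb P(N=n)=\frac{(4\pi^2\alpha)^n}{(2n)!}\cdot\frac{1+o(1)}{\cosh(\pi\sqrt{3\alpha-3})-\cos(\pi\sqrt{\alpha+3})}.$$

*$(ii)$ Given $N=n$, the function $\sqrt n\,(n^{-1/\alpha}h_Z-1)$ converges in law in $H^1$ to a centred Gaussian function $\xi$. The coefficients $\hat\xi(k)$, $k\ge0$, are independent. The coefficient $\hat\xi(0)$ has variance $\alpha^{-2}$. For $k\ge1$, $\hat\xi(k)$ is circularly symmetric with $\mathbb E|\hat\xi(k)|^2=3/(2\Lambda_k)$.*

### 5.3 Some remarks

**Remark 5.3 (Hilhorst's formula).** For the typical planar Poisson–Voronoi cell, take $\alpha=2$. We obtain
$$\mathbb P(N=n)\sim\frac{C_0}{4\pi^2}\frac{(8\pi^2)^n}{(2n)!},\qquad C_0=\prod_{k\ge1}\Big(1-\frac1{k^2}+\frac4{k^4}\Big)^{-1}=\frac{4\pi^2}{\cosh(\pi\sqrt3)-\cos(\pi\sqrt5)}=0.3443\ldots,$$
which is the prediction of [8]. Comparison with Theorem 5.1 gives $c_2=e^2/4$, in agreement with [1].

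**Remark 5.4 (What is not proved).** For $d\ge3$ we characterize $c_d$ through a model on the paraboloid, but we do not evaluate it. We do not decide whether the maximizer in Theorem 4.1 is unique for every $K$. Theorem 5.2 does not cover $\alpha=1,4,9,\ldots$, where our change of variables degenerates.

## 6 Proofs

### 6.1 Proof of Theorem 3.1

We first state a lemma on the model that serves as the reference block. Let $g$ be a quadratic polynomial on $\mathbb R^D$ with positive definite Hessian $H$. Let $E\subset\mathbb R^D$ be bounded and Jordan measurable with $|E|>0$, and let $\delta>0$.

Denote by $\mathcal C_n(E,g,\delta)$ the set of $(x_i,y_i)_{i\le n}\in(E\times\mathbb R)^n$ for which there are slopes $p_i\in\mathbb R^D$ with
$$|y_i-g(x_i)|\le\delta^2,\qquad|p_i-\nabla g(x_i)|\le\delta,\qquad y_j\ge y_i+p_i\cdot(x_j-x_i)\quad\text{for all }i,j.$$
Put
$$z_n(E,g,\delta):=\frac{|\mathcal C_n(E,g,\delta)|}{n!},\qquad z_0:=1,\qquad\Xi_\lambda(E,g,\delta):=\sum_{n\ge0}\lambda^nz_n(E,g,\delta).$$

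Let $I:=[0,1]^D$. If $Q=b+sI$ is a cube of side $s$, a map of the form $(x,y)\mapsto(b+sx,\ s^2y+\text{affine}(x))$ shows that
$$z_n(Q,g,s\delta)=s^{(d+1)n}z_n(I,g,\delta).\tag{7}$$
Adding an affine function to $g$ does not change these quantities. With $q(x):=|x|^2/2$, define
$$\gamma:=\lim_{\delta\downarrow0}\limsup_{n\to\infty}n^{1/a}z_n(I,q,\delta)^{1/n},\qquad\kappa:=\frac{\gamma^a}{ae},\qquad c_d:=\frac\gamma e.$$
The limit in $\delta$ exists by monotonicity.

**Lemma 6.1.** *We have $0<\gamma<\infty$. Moreover, with $w:=|E|(\det H)^{1/(d+1)}$:*

*$(i)$ $\lim_{\delta\downarrow0}\limsup_{\lambda\to\infty}\lambda^{-a}\log\Xi_\lambda(E,g,\delta)\le\kappa w$;*

*$(ii)$ $\liminf_{n\to\infty}n^{1/a}z_n(E,g,\delta)^{1/n}\ge\gamma w^{1/a}$ for every $\delta>0$.*

The lemma is proved at the end of this subsection.

We work in $2d$ charts, one for each facet of $[-1,1]^d$, and describe the chart of the facet with last coordinate $1$. To $(x,y)\in[-1,1]^D\times\mathbb R$ associate
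$$u=\frac{(x,1)}{|(x,1)|},\qquad r=\frac y{|(x,1)|}.$$
In these coordinates $\mu$ has the continuous density $\tilde\rho(x,y)=\rho(u,r)|(x,1)|^{-d-1}$. The condition $r=h_P(u)$ says that $(x,y)$ lies on the graph of the convex function $h_P(\cdot,1)$.

Put $G:=h_L(\cdot,1)$. By homogeneity of $h_L$, we have $\det\nabla^2G(x)=|(x,1)|^{-d-1}f_L(u)$ almost everywhere. Also $du=|(x,1)|^{-d}dx$. Hence
$$A_\rho(L)=\sum_{\text{charts}}\int_{[-1,1]^D}\tilde\rho(x,G(x))^a\,(\det\nabla^2G(x))^{1/(d+1)}\,dx.\tag{8}$$
Below, we divide each copy of $[-1,1]^D$ into cubes of side $s$, where $2/s$ is an integer.

*Proof of Part $(i)$.*

*Step 1: Factorization.* For a cube $Q$ of the grid, let $m_n(Q,\varepsilon)$ be the $\mu^n$-measure of the $n$-tuples over $Q$ that lie on the graph of $h_{L'}(\cdot,1)$ for some $L'\in\mathcal K$ with $d_H(L',L)\le\varepsilon$. Set $Y_\lambda(Q,\varepsilon):=\sum_n\lambda^nm_n(Q,\varepsilon)/n!$. Sorting the $n$ points according to their cubes gives
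$$\sum_n\frac{\lambda^n}{n!}\mu^n(\mathcal P_n(L,\varepsilon))\le\prod_QY_\lambda(Q,\varepsilon).\tag{9}$$
Define a non-negative step function by
$$\beta_s(x):=s^{-D}\lim_{\varepsilon\downarrow0}\limsup_{\lambda\to\infty}\lambda^{-a}\log Y_\lambda(Q,\varepsilon),\qquad x\in Q.$$

*Step 2: Uniform integrability of $\beta_s$.* Let $b$ be the centre of $Q$, and let $\ell$ be an affine function supporting $G$ at $b$. The cube $Q$ lies in the convex hull of the points $b\pm Dse_k$, $k\le D$. Since $G-\ell$ is convex and non-negative, on $Q$ we have
$$0\le G-\ell\le O_Q:=\sum_{k=1}^D\big[G(b+Dse_k)-2G(b)+G(b-Dse_k)\big].$$
The points counted by $m_n(Q,\varepsilon)$ thus lie in a parallelepiped of volume $s^D(O_Q+C\varepsilon)$, on which $\tilde\rho$ is bounded. They also lie on the boundary of their convex hull. Lemma 2.1 and the identity $D(1-a)=2a$ give
$$\beta_s\le C(O_Q/s^2)^a\quad\text{on }Q.$$

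Along a row of cubes in direction $e_k$, the $k$th second differences telescope. Their sum is at most $Cs$, because $G$ is Lipschitz. There are $O(s^{1-D})$ rows, so $\sum_QO_Q\le Cs^{2-D}$. Therefore
$$\sup_s\int\beta_s^{1/a}\,dx<\infty.$$
As $1/a>1$, the family $(\beta_s)$ is uniformly integrable.

*Step 3: The pointwise limit.* Let $x_0$ be a point at which $G$ has a second order expansion, with Hessian $H_0\ge0$. Let $Q$ be the grid cube containing $x_0$, and let $3Q$ be the concentric cube of side $3s$. Fix $t>0$, and let $g$ be the second order Taylor polynomial of $G+tq$ at $x_0$. Its Hessian $H_0+t\,\mathrm{Id}$ is positive definite.

The map $(x,y)\mapsto(x,y+tq(x))$ preserves volume. It sends the graph of $h_{L'}(\cdot,1)$ to that of the convex function $F:=h_{L'}(\cdot,1)+tq$. There are numbers $\eta_s\in(0,1)$, tending to $0$ with $s$, such that
$$|F-g|\le\eta_s^2s^2\quad\text{on }3Q$$
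whenever $\varepsilon$ is small enough in terms of $s$.

If $p$ is a subgradient of $F$ at $x\in Q$ and $e$ is a unit vector, then
$$p\cdot e\le\frac{F(x+\eta_sse)-F(x)}{\eta_ss}\le\nabla g(x)\cdot e+C\eta_ss.$$
So the transformed tuples belong to $\mathcal C_n(Q,g,C\eta_ss)$. Let $R_s$ be the supremum of $\tilde\rho$ over the original points concerned. For $\varepsilon\le s$ it tends to $\tilde\rho(x_0,G(x_0))$ as $s\to0$. By (7),
$$Y_\lambda(Q,\varepsilon)\le\Xi_{\lambda R_ss^{d+1}}(I,g,C\eta_s).$$
We apply Lemma 6.1$(i)$, use $(d+1)a=D$, and then let $t\downarrow0$. This gives
$$\limsup_{s\to0}\beta_s(x_0)\le\kappa\,\tilde\rho(x_0,G(x_0))^a(\det H_0)^{1/(d+1)}.$$

*Step 4: The saddle point.* By Steps 2 and 3, the reverse Fatou lemma and (8),
$$\limsup_{s\to0}\sum_{\text{charts}}\int\beta_s\,dx\le\kappa A_\rho(L).$$
Fix $A'>A_\rho(L)$, and choose $s$ and then $\varepsilon$ small. By (9), for all large $\lambda$ and all $n$,
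$$\frac{\mu^n(\mathcal P_n(L,\varepsilon))}{n!}\le\lambda^{-n}e^{\kappa A'\lambda^a}.$$
At the saddle point $\lambda^a=n/(a\kappa A')$, the right-hand side equals $\big(\gamma(A'/n)^{1/a}\big)^n$. Stirling's formula completes the proof of Part $(i)$.

*Proof of Part $(ii)$.*

*Step 1: Reduction to smooth bodies.* Let $\psi_k$ be a smooth approximate identity on $SO(d)$, and define $L_k$ by
$$h_{L_k}(u)=\frac1k+\int h_L(\vartheta u)\psi_k(\vartheta)\,d\vartheta,\qquad u\in S.$$
Then $L_k\to L$, the function $h_{L_k}$ is smooth, and $L_k$ has the ball $B/k$ as a Minkowski summand.

The Hessian measure of $h_L$ dominates its absolutely continuous part. Moreover $\det^{1/(d+1)}$ is increasing and concave on non-negative $D\times D$ matrices. Hence
$$f_{L_k}(u)^{1/(d+1)}\ge\int f_L(\vartheta u)^{1/(d+1)}\psi_k(\vartheta)\,d\vartheta.$$
The right-hand side converges to $f_L^{1/(d+1)}$ in $L^1(S)$, so $\liminf_kA_\rho(L_k)\ge A_\rho(L)$. We may therefore assume that $h:=h_L$ is smooth, that its Hessian on $u^\perp$ is positive definite, and that
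$$h(u')-\nabla h(u)\cdot u'\ge c|u'-u|^2,\qquad u,u'\in S,\tag{10}$$
where $\nabla h$ is the gradient in $\mathbb R^d$.

*Step 2: Gluing.* Fix $\eta\in(0,1)$. Shrink each grid cube about its centre by the factor $1-\eta$, and call the resulting cubes $Q_j$. Their images in $S$ are at mutual distance at least $c\eta s$. Let $g_j$ be the second order Taylor polynomial of $G$ at the centre of $Q_j$, with Hessian $H_j$.

For every $j$, choose any tuple in $\mathcal C_{n_j}(Q_j,g_j,s^{3/2})$, where $n_j\ge1$ and $\sum_jn_j=n$. We claim that, for $s$ small in terms of $\eta$ and $\varepsilon$, almost every such choice belongs to $\mathcal P_n(L,\varepsilon)$.

For the $i$th point, define $v_i\in\mathbb R^d$ by $v_i\cdot(x,1)=y_i+p_i\cdot(x-x_i)$ in its chart. Then
$$v_i\cdot u_i=r_i,\qquad|r_i-h(u_i)|\le Cs^3,\qquad|v_i-\nabla h(u_i)|\le Cs^{3/2}.$$
If the points $i$ and $k$ are over the same cube, then $v_i\cdot u_k\le r_k$ by definition. Otherwise $t:=|u_k-u_i|\ge c\eta s$, and (10) gives
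$$\begin{aligned}r_k-v_i\cdot u_k&=[r_k-h(u_k)]+[h(u_k)-\nabla h(u_i)\cdot u_k]+(\nabla h(u_i)-v_i)\cdot(u_k-u_i)+[h(u_i)-r_i]\\&\ge ct^2-Cs^{3/2}t-Cs^3>0\end{aligned}$$
for small $s$. Thus $v_i\in P$, and the $i$th hyperplane touches $P$. For almost every tuple the hyperplanes are in general position, and then each of them carries a facet.

The $u_i$ are $Cs$-dense in $S$. The constraints $x\cdot u_i\le h(u_i)+Cs^3$ therefore give $h_P\le h+Cs$, and the inclusions $v_i\in P$ give $h_P\ge h-Cs$. This proves the claim.

*Step 3: Counting.* Let $\rho_j>0$ be the infimum of $\tilde\rho$ on $\{x\in Q_j,\ |y-g_j(x)|\le s^3\}$. Put
$$w_j:=\rho_j^a|Q_j|(\det H_j)^{1/(d+1)},\qquad w:=\sum_jw_j,$$
and take $n_j=nw_j/w+O(1)$. By Step 2 and Lemma 6.1$(ii)$, as $n\to\infty$,
$$\frac{\mu^n(\mathcal P_n(L,\varepsilon))}{n!}\ge\prod_j\rho_j^{n_j}z_{n_j}(Q_j,g_j,s^{3/2})\ge\big((\gamma-o(1))(w/n)^{1/a}\big)^n.$$
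By (8), $w\to(1-\eta)^DA_\rho(L)$ as $s\to0$. Letting $\eta\downarrow0$ completes the proof. $\square$

*Proof of Lemma 6.1.* Lemma 2.1 gives $\gamma<\infty$. Subtract the affine part of $g$ and substitute $x\mapsto H^{1/2}x$. This multiplies volumes by $(\det H)^{1/2}$ and changes $\delta$ by at most a bounded factor. Since
$$(\det H)^{-1/2}|H^{1/2}E|^{1/a}=w^{1/a},$$
it suffices to treat $g=q$.

*Part $(i)$.* Let $\gamma'>\gamma$. For small $\delta$, Stirling's formula gives $z_n(I,q,\delta)\le C(\gamma'e^{-1/a})^n(n!)^{-1/a}$. By (5),
$$\Xi_\lambda(I,q,\delta)\le C\exp\big((\lambda\gamma')^a/(ae)\big).$$
This proves $(i)$ for $E=I$, and by (7) for every cube. The conditions defining $\mathcal C_n$ pass to subtuples, so
$$\Xi_\lambda(E\cup E',q,\delta)\le\Xi_\lambda(E,q,\delta)\,\Xi_\lambda(E',q,\delta).$$
Covering $E$ by finitely many cubes of total volume close to $|E|$ proves $(i)$.

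*Part $(ii)$.* Fix $\eta>0$ and $k\in\mathbb N$, and let $m:=\lceil n/k\rceil$. The set $E$ contains $m$ cubes of side $s=s_n$, at mutual distance at least $\eta s$, with $ms^D\to|E|(1+\eta)^{-D}$.

Over each of these cubes $Q$ but one, choose a tuple in $\mathcal C_k(Q,q,s\eta/4)$. Over the last cube, choose such a tuple with the remaining $k'\le k$ points. If $x_i,x_j$ are in different cubes, then $t:=|x_j-x_i|\ge\eta s$ and
$$y_j-y_i-p_i\cdot(x_j-x_i)\ge\frac{t^2}2-\frac{s\eta}4\,t-\frac{s^2\eta^2}8>0.$$
Hence the union belongs to $\mathcal C_n(E,q,\delta)$ as soon as $s\eta/4\le\delta$. By (7),
$$z_n(E,q,\delta)\ge s^{(d+1)n}\,z_k(I,q,\eta/4)^{m-1}\,z_{k'}(I,q,\eta/4).$$
All these factors are positive, since the sets $\mathcal C_k(I,q,\eta/4)$ have interior points. Consequently
$$\liminf_{n\to\infty}n^{1/a}z_n(E,q,\delta)^{1/n}\ge k^{1/a}z_k(I,q,\eta/4)^{1/k}\Big(\frac{|E|}{(1+\eta)^D}\Big)^{1/a}.$$
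The right-hand side does not depend on $\delta$, so the choice $k=1$, $E=I$ shows that $\gamma>0$. Taking the upper limit in $k$ and then letting $\eta\downarrow0$ proves $(ii)$. $\square$

### 6.2 Proof of Theorem 4.1

Let $M\in\mathcal K$ with $M\subset K$. Let $p_n(M,\varepsilon)$ be the probability that the $n$ points are in convex position and that their hull is within distance $\varepsilon$ of $M$. We claim that
$$\lim_{\varepsilon\downarrow0}\liminf_{n}n^{2/D}p_n(M,\varepsilon)^{1/n}=\lim_{\varepsilon\downarrow0}\limsup_{n}n^{2/D}p_n(M,\varepsilon)^{1/n}=\frac{c_d\,\Omega(M)^{1/a}}{|K|}.\tag{11}$$

If $M$ has empty interior, the points lie in a parallelepiped of volume $O(\varepsilon)$. Then (11) follows from Lemma 2.1.

Otherwise, place the origin in the interior of $M$, let $L$ be the polar of $M$, and write the points as $u_i/r_i$ with $r_i>0$. Lebesgue measure becomes $r^{-d-1}du\,dr$. Polarity is a homeomorphism on the bodies containing the origin in their interior. It maps a hull with $n$ vertices to the polytope (1) with $n$ facets.

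Choose a continuous $\rho$ equal to $r^{-d-1}$ near the graph of $h_L$. By (3), $A_\rho(L)=\Omega(M)$. Theorem 3.1$(i)$ now gives the upper bound in (11).

For the lower bound, apply Theorem 3.1$(ii)$ to the polar of $tM$, with $t<1$. Since $tM\subset\operatorname{int}K$, all hulls close enough to $tM$ are contained in $K$. Finally, $\Omega(tM)=t^{ad}\Omega(M)\to\Omega(M)$ as $t\uparrow1$. This proves (11).

The space $\{M\in\mathcal K:M\subset K\}$ is compact. So (11) and finite coverings give the upper bound on every closed set, while (11) gives the lower bound on every open set directly. Applying both bounds to the whole space proves $(i)$. Dividing by $p(n,K)$ proves $(ii)$. $\square$

### 6.3 Proof of Theorem 5.1

*Step 1: Removing the scale.* A dilation by $t$ multiplies both $\mu_\alpha$ and $\Phi$ by $t^\alpha$. By (4), given $N=n$, the variable $\Phi(Z)$ has the Gamma law with shape $n$ and scale one. This is the classical complementary theorem; see [4]. The same scaling shows that, for dilation invariant $\mathcal E$,
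$$\mathbb P(N=n,\ Z\in\mathcal E)=\mu_\alpha^n\{P\in\mathcal E\text{ has $n$ facets},\ 0\in P,\ \Phi(P)\le1\}.\tag{12}$$

For the typical cell, take $\mathcal E$ also translation invariant. Then the measure of the tuples with $\Phi(P)\le t$ and Steiner point in $B$ is proportional to $t^{n-d}$. So (12) holds with the Steiner point condition in place of $0\in P$, and with an extra factor $C(n-d)!/n!$. This factor does not affect $n$th roots in the limit.

In both cases, the constraints on $P$ define a compact set $\mathcal F\subset\mathcal K$.

*Step 2: The variational problem.* Let $\rho$ be the density of $\mu_\alpha$. Let $L\in\mathcal F$ and $h:=h_L$. By Jensen's inequality and (2),
$$A_\rho(L)^{1/a}=\alpha\omega^{2/D}\big\langle(h^{\alpha-1}f_L^{1/D})^a\big\rangle^{1/a}\le\alpha\omega^{2/D}\langle h^{\alpha-1}\sigma_L\rangle.$$

Suppose $\alpha>1$, so that $h\ge0$. Integrate $(h+\eta)^{\alpha-1}$ against the non-negative measure $h+D^{-1}\Delta h$, integrate by parts, and let $\eta\downarrow0$. With $\nabla$ now the spherical gradient, Fatou's lemma gives
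$$\langle h^{\alpha-1}\sigma_L\rangle\le\Phi(L)-\frac{\alpha-1}D\big\langle h^{\alpha-2}|\nabla h|^2\mathbf 1_{\{h>0\}}\big\rangle.$$
Hence $A_\rho(L)^{1/a}\le\alpha\omega^{2/D}$, and equality forces $h\equiv1$.

If $\alpha=1$, then $\langle\sigma_L\rangle\le\langle h\rangle\le1$, and the same bound holds. Equality forces $\sigma_L\equiv1$ and the absence of a singular part. Then $h+D^{-1}\Delta h=1$, so $h-1$ is linear and $L$ is a unit ball.

*Step 3: Conclusion.* Cover $\mathcal F$ by finitely many neighbourhoods supplied by Theorem 3.1$(i)$. By (12) and Step 2, this gives the upper bound in Part $(i)$. For the lower bound, apply Theorem 3.1$(ii)$ to $tB$ with $t<1$. Polytopes close to $tB$ belong to $\mathcal F$, and $A_\rho(tB)^{1/a}=\alpha\omega^{2/D}t^\alpha$.

For Part $(ii)$, take the closure of the set of $L\in\mathcal F$ with $\Phi(L)>0$ and $d_H(\Phi(L)^{-1/\alpha}L,\mathcal B)\ge\varepsilon$. It is compact and contains no element of $\mathcal B$. By Step 2, each of its points has a neighbourhood for which the upper limit in Theorem 3.1$(i)$ is strictly below $c_d\alpha\omega^{2/D}$. A finite covering and Part $(i)$ give the claim. $\square$

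### 6.4 Proof of Theorem 5.2

Let $h$ be the support function of $n^{-1/\alpha}Z$, as a function of the angle $\theta$. This rescaled cell is generated by the intensity $\tau\alpha r^{\alpha-1}dr\,d\theta$, where $\tau:=n/(2\pi)$.

By Theorem 5.1 and the Gamma law of $\Phi(Z)$, we have $\|h-1\|_\infty\to0$ in probability given $N=n$. Since $h''+h$ is a non-negative measure of mass $\int h$,
$$\int h'^2=-\int(h-1)h''\le2\|h-1\|_\infty\int h.$$
Therefore
$$\mathbb P(h\in\mathcal U\mid N=n)\to1\quad\text{for every neighbourhood $\mathcal U$ of $1$ in }H^1.\tag{13}$$

*Step 1: The marks.* Let $0\le\theta_1<\dots<\theta_n<2\pi$ be the angles of the outer normals. Let $\varphi_i:=\theta_{i+1}-\theta_i\in(0,\pi)$ be their cyclic gaps, and put $h_i:=h(\theta_i)$. Then $h''+h=\sum_i\ell_i\delta_{\theta_i}$, where the edge lengths are
$$\ell_i=\frac{h_{i+1}-h_i\cos\varphi_i}{\sin\varphi_i}+\frac{h_{i-1}-h_i\cos\varphi_{i-1}}{\sin\varphi_{i-1}}=:(J_0h)_i.$$
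Define
$$w_i:=\ell_ih_i^{\alpha-1},\qquad W:=\sum_iw_i\delta_{\theta_i}=\Psi(h),\qquad\Psi(h):=h^{\alpha-1}(h''+h).$$
The measure $W$ is the $L_p$ surface area measure of [15], with $p=2-\alpha$. Integration by parts gives
$$\int h^\alpha=\sum_iw_i+(\alpha-1)\int h^{\alpha-2}h'^2.\tag{14}$$

The space $H^1$ is an algebra of continuous functions that acts on $H^{-1}$ by multiplication. So $\Psi$ is a smooth map into $H^{-1}$ near $1\in H^1$. Its derivative at $1$ is $\xi\mapsto\xi''+\alpha\xi$, which has a bounded inverse $\Gamma$ because $\alpha$ is not a square.

By the inverse function theorem, $\Psi$ is a diffeomorphism between neighbourhoods $\mathcal U$ and $\mathcal V$ of $1$, and
$$\Psi^{-1}(W)=1+\Gamma(W-1)+O(\|W-1\|_{H^{-1}}^2).\tag{15}$$
The linear term is a shot noise. Its marks are the $w_i$, and its shot shape is the Green function of $\partial_\theta^2+\alpha$.

Take $\mathcal U$ so small that $h>1/2$ on it. If $W=\sum_iw_i\delta_{\theta_i}\in\mathcal V$ with all $w_i>0$, then $h=\Psi^{-1}(W)$ solves
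$$h''+h=\sum_iw_ih_i^{1-\alpha}\delta_{\theta_i}.$$
So $h$ is the support function of an $n$-gon with these normals. For fixed angles, $(h_i)\mapsto(w_i)$ is therefore a bijection from the $n$-gons with $h\in\mathcal U$ onto $\{w\in(0,\infty)^n:W\in\mathcal V\}$.

*Step 2: The Jacobian.* We have
$$\frac{\partial w}{\partial h}=\operatorname{diag}(h_i^{\alpha-1})\,J,\qquad J:=J_0+(\alpha-1)\operatorname{diag}(\ell_i/h_i).$$
The off-diagonal entries of $J$ are $1/\sin\varphi_i$. The solutions of the recurrence $Jy=0$ are the values at the $\theta_i$ of the solutions of
$$y''+y+(\alpha-1)\frac{h''+h}h\,y=0.$$
Let $T_h$ be the monodromy matrix of this equation. By (6),
$$|\det J|=\frac{|2-\operatorname{tr}T_h|}{\prod_i\sin\varphi_i}.\tag{16}$$

Put $U:=(\alpha-1)h'/h$ and $y_1:=y'+Uy$. The equation becomes
$$y'=y_1-Uy,\qquad y_1'=Uy_1-\Big(\alpha+\frac{\alpha U^2}{\alpha-1}\Big)y.$$
As $h\to1$ in $H^1$, these coefficients converge in $L^1$ to those of $y''+\alpha y=0$. By Gronwall's lemma,
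$$|2-\operatorname{tr}T_h|\to4\sin^2(\pi\sqrt\alpha)>0.\tag{17}$$
We shrink $\mathcal U$, and $\mathcal V$ with it, so that $|2-\operatorname{tr}T_h|\ge c$ for all polygons with $h\in\mathcal U$.

*Step 3: The reference law and the residue.* By (4), (14) and (16), the probability $\mathbb P(N=n,\ h\in\mathcal U)$ equals
$$\alpha^n\int_{\theta_1<\dots<\theta_n}\prod_i\varphi_i\int_{(0,\infty)^n}R_n\prod_i\tau e^{-\tau w_i}\,dw\,d\theta,$$
where, with $h=\Psi^{-1}(W)$,
$$R_n:=\mathbf 1\{W\in\mathcal V\}\,\frac{\exp\big(-(\alpha-1)\tau\int h^{\alpha-2}h'^2\big)}{|2-\operatorname{tr}T_h|}\prod_i\frac{\sin\varphi_i}{\varphi_i}.$$
Note that $0\le R_n\le1/c$.

The weight $\prod_i\varphi_i$ is the volume of the ways of inserting one extra point in each gap. Its total mass is thus $2(2\pi)^{2n}/(2n)!$. After normalization, it is the law of every second point among $2n$ independent uniform points $X_1,\dots,X_{2n}$ on the circle, the parity being chosen by a fair coin.

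Let $\mathbb E_0$ refer to this law for the angles, together with $w_i=E_i/\tau$, where the $E_i$ are independent standard exponentials, independent of the angles. We have proved that
$$\mathbb P(N=n,\ h\in\mathcal U)=\frac{2(4\pi^2\alpha)^n}{(2n)!}\,\mathbb E_0[R_n].\tag{18}$$

*Step 4: Convergence of the residue.* Decompose
$$W-1=\frac{2\pi}n\sum_{i=1}^n(E_i-1)\delta_{\theta_i}+\Big(\frac\pi n\sum_{j=1}^{2n}\delta_{X_j}-1\Big)+\nu_n.$$
The measure $\nu_n$ has alternating masses $\pm\pi/n$. Its primitive is bounded by $\pi/n$, so $\|\nu_n\|_{H^{-1}}=O(1/n)$.

Multiply the other two terms by $\sqrt n$. For $k\ne0$, their $k$th Fourier coefficients have second moments $1$ and $1/2$ respectively. For $k=0$ the second moments are $1$ and $0$. Since $\sum_k(1+k^2)^{-1}<\infty$, both terms are tight in $H^{-1}$.

Apply the central limit theorem to the second term, and to the first term conditionally on the angles. The conditional covariances converge, because the empirical law of the angles tends to the uniform law. It follows that $\sqrt n(W-1)$ converges in law in $H^{-1}$ to a centred Gaussian element with independent Fourier coefficients $(g_k)_{k\ge0}$. Here $g_0$ is standard normal. For $k\ge1$, $g_k$ is circularly symmetric and $|g_k|^2$ is exponential with mean $3/2$.

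By (15), $\sqrt n(h-1)$ converges in law in $H^1$ to the function with coefficients $g_k/(\alpha-k^2)$. Also $\max_i\varphi_i\to0$ in probability, so $\prod_i(\sin\varphi_i/\varphi_i)\to1$ in probability. Together with (17), this shows that $R_n$ converges in law, jointly with $\sqrt n(h-1)$, to
$$\frac1{4\sin^2(\pi\sqrt\alpha)}\exp\Big(-\sum_{k\ge1}\frac{2(\alpha-1)k^2}{(k^2-\alpha)^2}|g_k|^2\Big).\tag{19}$$
Now $(k^2-\alpha)^2+3(\alpha-1)k^2=\Lambda_k$. Bounded convergence and Euler's product for the sine give
$$\mathbb E_0[R_n]\to\frac1{4\sin^2(\pi\sqrt\alpha)}\prod_{k\ge1}\frac{(k^2-\alpha)^2}{\Lambda_k}=\frac1{4\pi^2\alpha}\prod_{k\ge1}\frac{k^4}{\Lambda_k}.$$

Let $\zeta:=(\sqrt{\alpha+3}+i\sqrt{3\alpha-3})/2$. Then $|\zeta|^2=\alpha$ and $\Lambda_k=|k^2-\zeta^2|^2$. Hence
$$\prod_{k\ge1}\frac{\Lambda_k}{k^4}=\frac{|\sin\pi\zeta|^2}{\pi^2\alpha}=\frac{\cosh(\pi\sqrt{3\alpha-3})-\cos(\pi\sqrt{\alpha+3})}{2\pi^2\alpha}.$$
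Part $(i)$ now follows from (13) and (18).

For Part $(ii)$, insert a bounded continuous function of $\sqrt n(h-1)$ on both sides of (18). The limit law is that of the coefficients $g_k/(\alpha-k^2)$, reweighted by (19) and normalized. This leaves the coefficient $g_0/\alpha$ unchanged. For $k\ge1$, it changes the variance to
$$\Big(\tfrac23(k^2-\alpha)^2+2(\alpha-1)k^2\Big)^{-1}=\frac3{2\Lambda_k}.\qquad\square$$

### 6.5 Proof of Lemma 2.1

By affine invariance, we may take $\Pi=[0,1]^d$. By Bronshtein's theorem [5], the compact convex subsets of $\Pi$ admit, for $\varepsilon\le1$, an $\varepsilon$-net for $d_H$ with at most $\exp(C\varepsilon^{-D/2})$ elements.

Suppose the convex hull is within $\varepsilon$ of an element $M$ of the net. Then its boundary lies in the $\varepsilon$-neighbourhood of $\partial M$, which has volume at most $C\varepsilon$. Taking $\varepsilon=n^{-2/D}$ gives
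$$v_n\le(Cn^{-2/D})^n\le C^n(n!)^{-2/D}.$$
This is the first inequality, and the second follows from (5). $\square$
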